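\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2(\mathbb{R})}
\newcommand{\wG}{\widehat{\Gamma}}
\newcommand{\PS}{\widehat{\mathrm{PS}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Weighted Zetas and Isospectral Potentials]{Weighted Zeta Functions and Isospectral Potentials on Hyperbolic Surfaces}
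\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on almost every closed hyperbolic surface the spectrum of $\Delta+V$ determines the smooth potential $V$ up to isometries. This treats constant curvature, where the hypothesis of the classical theorem of Guillemin and Kazhdan \cite{GK80} always fails. On all finite covers of these surfaces we show that isospectrality, with or without potentials, can only come from Sunada's construction. Both results rest on recovering the weight from the weighted sums over closed geodesics studied by Schütte and Weich \cite{SW21}. Combining this with their residue formula, we also prove that the Patterson-Sullivan distributions of these surfaces are complete.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Guillemin and Kazhdan \cite{GK80} showed in 1980 that one can hear a potential on a closed negatively curved surface whose length spectrum is simple. No hyperbolic surface has this property, since its length multiplicities are always unbounded \cite{Hor72,Ran80}, and on some hyperbolic surfaces the conclusion is false \cite{Bro87}. To our knowledge it has remained open whether the conclusion holds on any of them. We show that it holds on almost all of them. The idea we take from Schütte and Weich \cite{SW21} is to insert a weight into a sum over closed orbits and to regard the resulting spectral data as functionals of that weight. We use it in the opposite direction and ask whether these data determine the weight.

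\subsection{Statement of results}

All surfaces are closed, connected and orientable, and all potentials are smooth and real. A \emph{surface group} is a discrete, cocompact, torsion-free subgroup $\Gamma$ of $\mathrm{PSL}_2(\R)$. Functions on $M=\Gamma\backslash\Hy^2$ are identified with their lifts to $\Hy^2$, and $\PGL$ with the full isometry group of $\Hy^2$.

Let $M$ have genus $g$. We call $M$ and $\Gamma$ \emph{very general} if the traces of $\Gamma$ generate a field of transcendence degree $6g-6$ over $\Q$. This excludes a countable union of proper analytic subsets of Teichmüller space, which is both meagre and of measure zero. We write $\wG=\Gamma$ if $g\geq3$. If $g=2$, then $\wG$ denotes the extension of $\Gamma$ by the hyperelliptic involution.

Two subgroups $\Gamma_1,\Gamma_2$ of finite index in a group $H$ are \emph{almost conjugate} if the representations of $H$ on $\C[\Gamma_1\backslash H]$ and $\C[\Gamma_2\backslash H]$ are isomorphic. By Sunada's theorem \cite{Sun85,Bro87}, an $H$-invariant potential then has the same spectrum on both quotients. Our main result is a converse.

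\begin{theorem}[Classification of Isospectral Potentials]\label{thm:main}
Let $\Gamma$ be very general, $\Gamma_1\subseteq\Gamma$ a subgroup of finite index, and $\Gamma_2$ an arbitrary surface group. Let $V_j$ be a potential on $M_j=\Gamma_j\backslash\Hy^2$. Then $\Delta_{M_1}+V_1$ and $\Delta_{M_2}+V_2$ have the same eigenvalues with multiplicities if and only if there is $h\in\PGL$ such that
\begin{enumerate}
\item $V_2=V_1\circ h$,
\item $\Gamma_1$ and $h\Gamma_2h^{-1}$ are almost conjugate subgroups of $H=\{x\in\wG\mid V_1\circ x=V_1\}$.
\end{enumerate}
\end{theorem}

No genericity, smallness or analyticity is required of the potentials. We single out three consequences.

\begin{corollary}[Hearing a Potential]\label{cor:main}
Let $M$ be very general of genus $g$, and let $M_1\to M$ be a cover of degree $d<\infty$.
\begin{enumerate}
\item If $g\geq3$, two isospectral potentials on $M$ are equal. If $g=2$, they are equal or exchanged by the hyperelliptic involution.
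\item At most $2d$ potentials on $M_1$ share a given spectrum. In particular, every continuous isospectral family of potentials on $M_1$ is constant.
\item Every hyperbolic surface isospectral to $M_1$ covers $M$ and is related to $M_1$ by Sunada's construction.
\end{enumerate}
\end{corollary}

For our second theorem let $\varphi_t$ be the geodesic flow on $SM$ and $X$ its generator. The \emph{weighted zeta function} with weight $f\in C^\infty(SM)$ is
\begin{equation*}
Z_f(\lambda)=\sum_\gamma\frac{\e^{-\lambda T_\gamma}}{4\sinh^2(T_\gamma/2)}\int_{\gamma^\#}f ,
\end{equation*}
where $\gamma$ runs over oriented closed geodesics, $T_\gamma$ is the length and $\gamma^\#$ the underlying primitive geodesic. By \cite[Thm.~1.1]{SW21} it extends meromorphically to $\C$, and its residue at $\lambda_0$ is the value $\mathcal T_{\lambda_0}(f)$ of an invariant Ruelle distribution. Let $f^+$ be the average of $f$ over the group generated by $\wG/\Gamma$ and the flip $v\mapsto-v$. Then $Z_f=Z_{f^+}$. Distributions invariant under this group will be called \emph{symmetric}.

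\begin{theorem}[Residues Determine the Weight]\label{thm:res}
Let $M$ be very general and $f\in C^\infty(SM)$. If $f^+=Xu$ for a smooth function $u$, then $Z_f\equiv0$. Otherwise there is $c>0$ such that for all large $R$
\begin{equation*}
\sum_{0<r\leq R}\big|\mathrm{Res}_{\lambda=-1/2+\ii r}\,Z_f(\lambda)\big|\geq cR .
\end{equation*}
Consequently the $\mathcal T_{-1/2+\ii r}$, $r>0$, span a weak-$*$ dense subspace of the symmetric flow-invariant distributions on $SM$.
\end{theorem}

\subsection{Paper organization}

Section \ref{setup} describes very general surfaces and a three-dimensional degeneration in which $2g$ curves become cusps. Section \ref{trace} provides the weighted trace formula for the wave group.

Section \ref{solitary} contains the main new step. We show that appending high powers of the standard generators to an arbitrary word produces a closed geodesic which is determined by its length, up to isometries of the surface. In Section \ref{proof} these geodesics are used to separate weights and to prove Theorem \ref{thm:main}.

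Section \ref{ps} proves Theorem \ref{thm:res} and compares our results with earlier work. Appendix \ref{examples} gives explicit surfaces to which they apply.

\section{Geometric Setup}\label{setup}

We first record the algebraic properties of very general surfaces (Section \ref{setup.1}) and then the facts on Kleinian groups that we need (Section \ref{setup.2}). Throughout, $\Gamma$ is very general of genus $g$. We put $m=2g$ and fix standard generators $a_1,\dots,a_m$ with
\[
[a_1,a_2]\cdots[a_{m-1},a_m]=1 .
\]
They are represented by simple closed curves and form a basis of $H_1(M;\mathbb Z)$. The curves with odd index are pairwise disjoint, and so are those with even index. The translation length of $\gamma\in\mathrm{PSL}_2(\R)$ is denoted by $T_\gamma$.

\subsection{Very General Surfaces}\label{setup.1}

Fix a lift $\rho_0\colon\Gamma\to\SL(\R)$ of the inclusion. The $\SL(\C)$-characters of a finitely generated group form a closed affine variety defined over $\Q$. Its coordinates are finitely many traces, and every other trace is a rational polynomial in them \cite{CS83}. For $\Gamma$ this variety is irreducible of dimension $6g-6$ \cite{RBC96}. The character of $\rho_0$ is therefore a generic point over $\Q$, which means:
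\begin{itemize}
\item[(S)] Every polynomial relation with rational coefficients among the numbers $\tr\rho_0(\gamma)$ also holds among the $\tr\rho(\gamma)$, for every representation $\rho\colon\Gamma\to\SL(\C)$.
\end{itemize}
Diagonal representations give the $\tr\rho(a_i)$ arbitrary values. By (S), the numbers $\e^{T_{a_i}}$ are thus algebraically independent. In particular,
\begin{equation}\label{eq:distinct}
\text{the $2^m$ sums }\ \pm T_{a_1}\pm\dots\pm T_{a_m}\ \text{ are distinct.}
\end{equation}

\begin{lemma}[The Commensurator]\label{lem:comm}
The commensurator of $\Gamma$ in $\PGL$ is $\wG$. No hyperbolic element of $\wG\setminus\Gamma$ has the same translation length as an element of $\Gamma$.
\end{lemma}

\begin{proof}
Since $\Gamma$ has transcendental traces, it is not arithmetic. By Margulis' theorem \cite{Mar91} its commensurator is a cocompact lattice containing $\Gamma$. The transcendence degree of the trace field is at most the dimension of the Teichmüller space of this lattice, so that dimension is $6g-6$. By \cite{Gre63,Sin72}, the only proper orientation-preserving extension of a surface group with a Teichmüller space of the same dimension is the hyperelliptic one in genus two. An orientation-reversing element would halve the dimension. This proves the first claim.

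Now let $g=2$, and let $\tau\in\SL(\R)$ represent an elliptic involution in $\wG$, so that $\tau^2=-1$. The hyperelliptic involution maps every non-separating simple closed geodesic to its inverse \cite{HS89}. Hence the matrices $\tau\rho_0(a_i)\tau^{-1}$ and $\rho_0(\tau a_i\tau^{-1})$, which agree up to sign, have the same nonzero trace. They are equal, and the same follows for all elements of $\Gamma$. For $\beta=\tau\gamma$ with $\gamma\in\Gamma$ we get $(\tau\rho_0(\gamma))^2=-\rho_0(\beta^2)$, so $(\tr\beta)^2=2-\tr\rho_0(\beta^2)$. An equality $T_\beta=T_\delta>0$ with $\delta\in\Gamma$ would give
\[
2-\tr\rho_0(\beta^2)=(\tr\rho_0(\delta))^2 .
\]
This relation fails for the trivial representation, contradicting (S).
\end{proof}

\subsection{A Cusped Representation}\label{setup.2}

Let $\mathcal Q$ be the connected component containing $\rho_0$ of the set of quasi-Fuchsian $\SL(\C)$-characters of $\Gamma$. We use the following three results.

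\begin{itemize}
\item[(K1)] The closure of $\mathcal Q$ contains a discrete, faithful, geometrically finite representation $\rho_*$ whose parabolic elements are exactly the conjugates of the nontrivial powers of $a_1,\dots,a_m$. It is obtained by pinching the curves of odd index on one component of the conformal boundary and those of even index on the other \cite{Mas83,Ohs98}.
\item[(K2)] Among the characters of a surface group, the quasi-Fuchsian ones form an open set and the discrete faithful ones form a closed set \cite{Chu68,Jor76}.
\item[(K3)] A discrete faithful representation of a surface group is geometrically finite if and only if, for each $L$, only finitely many loxodromic conjugacy classes have translation length at most $L$. This follows from tameness \cite{Bon86}, since closed geodesics of bounded length exit every degenerate end. If in addition there are no parabolics, the representation is quasi-Fuchsian.
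\end{itemize}

We will also need the usual description of closed geodesics in a manifold with cusps. Word length with respect to a fixed finite generating set is written $|\cdot|$.

\begin{lemma}[Cusp Excursions]\label{lem:cusp}
Let $\theta$ be a discrete, faithful, geometrically finite representation of a surface group $\Lambda$ which has parabolics. Let $\mathcal B\subseteq\Lambda$ consist of a generator for each cusp and of the inverses of these generators. There is $C>0$ such that every $\beta\in\Lambda$ with $\theta(\beta)$ loxodromic is conjugate to a product
\begin{equation}\label{eq:word}
v_1c_1^{j_1}\cdots v_nc_n^{j_n},\qquad v_l\in\Lambda,\quad c_l\in\mathcal B,\quad j_l\geq0,
\end{equation}
and the translation length of $\theta(\beta)$ equals $s+e_1+\dots+e_n$ for some $s,e_l\geq0$ with
\[
n+\sum_l|v_l|\leq C(1+s),\qquad \big|e_l-2\log(1+j_l)\big|\leq C .
\]
\end{lemma}

\begin{proof}
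All cusps have rank one. Choose an invariant family of horoballs at the parabolic points with mutual distances at least one. After removing them, the convex core is compact. Let $e_l$ be the lengths of the excursions of the closed geodesic into the horoballs, and let $s$ be the remaining length. There are at most $s$ excursions.

Fix $o\in\Hy^3$. By compactness, a lifted excursion starts within bounded distance of some point $\theta(x_l)o$ and ends within bounded distance of $\theta(x_lc_l^{j_l})o$. Since
\begin{equation}\label{eq:parabolic}
d(o,\theta(c)^jo)=2\log(1+j)+O(1),\qquad c\in\mathcal B,
\end{equation}
we obtain the estimate for $e_l$. An arc of length $s'$ between two excursions stays within bounded distance of the orbit of $o$. It is therefore described by a word of length $O(1+s')$. If there is no excursion, we take $n=1$ and $j_1=e_1=0$.
\end{proof}

\section{A Weighted Trace Formula for the Wave Group}\label{trace}

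The spectrum gives access to weighted sums over closed geodesics through the wave trace. We recall the formula in Section \ref{trace.1} and compute the weights produced by a potential in Section \ref{trace.2}. Here $M_0=\Gamma_0\backslash\Hy^2$ is any hyperbolic surface. Pseudodifferential operators are classical, and principal symbols are viewed as functions on $SM_0$.

\subsection{Statement}\label{trace.1}

Let $q$ be an isometry of $M_0$ whose lifts to $\Hy^2$ lie in a surface group. For $L>0$ set
\[
\Fix(q,L)=\{z\in SM_0\mid\varphi_L(z)=\mathrm dq(z)\}.
\]
This is a finite union of closed orbits, namely the projected axes of those lifts of $q$ which have translation length $L$. It is nonempty only for a discrete set of $L$.

\begin{lemma}[Weighted Duistermaat-Guillemin Formula]\label{lem:trace}
Let $P$ be a positive self-adjoint pseudodifferential operator such that $P^2-\Delta$ has order zero. Let $B(t)$ be a smooth family of pseudodifferential operators of order $-n$ with principal symbols $b_t$. If $\Fix(q,L)$ is empty, then $\tr(q^*\e^{-\ii tP}B(t))$ is smooth near $t=L$. In general, if $\chi\in C_c^\infty(\R)$ is supported close enough to $L$ and $\chi(L)=1$, then as $R\to\infty$
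\[
\int\chi(t)\e^{\ii Rt}\tr\big(q^*\e^{-\ii tP}B(t)\big)\dd t
=\frac{R^{-n}\e^{\ii RL}}{2\sinh(L/2)}\int_{\Fix(q,L)}b_L+O(R^{-n-1}).
\]
\end{lemma}

This is the trace formula of \cite{DG75} for a Fourier integral operator with an amplitude. See \cite{Don78} for the contributions of individual deck transformations and \cite{Zel94} for the weight. All Morse indices vanish in negative curvature, so no further phases occur. For $q=\mathrm{id}$ and $b_L=f$, the integral on the right is $\sum_{T_\gamma=L}\int_{\gamma^\#}f$. Up to a positive factor this is the coefficient of $\e^{-\lambda L}$ in $Z_f$.

\subsection{Expansion in the Potential}\label{trace.2}

Only finitely many potentials $V$ will be compared at a time. Choose $C_0>0$ such that $C_0+V>0$ for all of them, and put
\[
P=\sqrt{\Delta+C_0},\qquad U_V(t)=\exp\big(-\ii t\sqrt{P^2+V}\big).
\]

\begin{lemma}[Moments as Weights]\label{lem:moments}
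Let $E$ be a finite-dimensional space of potentials on $M_0$. Let $\nu$ be a finitely supported signed measure on $E$ which annihilates all polynomials of degree less than $n$, where $n\geq0$. Then $\int U_V(t)\dd\nu(V)=\e^{-\ii tP}B(t)$ for a smooth family $B(t)$ of order $-n$ with principal symbol
\[
b_t(z)=\frac{(-\ii/2)^n}{n!}\int\Big(\int_0^tV(\varphi_sz)\dd s\Big)^n\dd\nu(V).
\]
\end{lemma}

\begin{proof}
Solve the equations
\[
PQ_1+Q_1P=V,\qquad PQ_l+Q_lP=-\sum_{0<j<l}Q_jQ_{l-j}\quad(l\geq2)
\]
recursively modulo smoothing operators. We may take $Q_l$ to be a homogeneous polynomial of degree $l$ in $V\in E$ with coefficients of order $1-2l$. The principal symbol of $Q_1$ is $V/2$. A square root with positive principal symbol is unique modulo smoothing operators, so $Q=\sqrt{P^2+V}-P$ has the asymptotic expansion $\sum_lQ_l$.

The operator $B_V(t)=\e^{\ii tP}U_V(t)$ solves
\[
\partial_tB_V=-\ii\,\e^{\ii tP}Q\e^{-\ii tP}B_V,\qquad B_V(0)=1 .
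\]
Iterate this equation and apply Egorov's theorem. Since $Q$ has order $-1$, this gives an asymptotic expansion $B_V(t)\sim\sum_{l\geq0}B_l(t;V)$, smooth in $t$, in which $B_l$ is homogeneous of degree $l$ in $V$. A term of $B_l$ containing $p$ factors $Q_j$ has order $p-2l$, and $p\leq l$. Thus $B_l$ has order $-l$, and only the term with $l$ factors $Q_1$ contributes to its principal symbol. That symbol is
\[
\frac1{l!}\Big(-\frac{\ii}{2}\int_0^tV\circ\varphi_s\dd s\Big)^l .
\]
Integration against $\nu$ removes the terms with $l<n$.
\end{proof}

\section{Geodesics Determined by Their Length}\label{solitary}

The trace formula only sees the sum of the contributions of all geodesics of one length. To isolate a single geodesic we consider, for $w\in\Gamma$ and $k\geq1$, the element
\[
\gamma_k(w)=w\,a_1^ka_2^k\cdots a_m^k .
\]
In order to compare different surfaces later, we allow the competing geodesic to come from another group.

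\begin{theorem}[Rigidity of Long Words]\label{thm:words}
Let $\Lambda$ be a surface group all of whose translation lengths occur in $\Gamma$. There is an integer $N\geq1$, equal to $1$ if $\Lambda=\Gamma$, with the following property. Let $w\in\Gamma$ and let $k$ be a multiple of $N$ which is sufficiently large in terms of $w$. Then for every $\beta\in\Lambda$ with $T_\beta=T_{\gamma_k(w)}$ there is $h\in\PGL$ such that
\[
h\,\langle w,a_1^N,\dots,a_m^N\rangle\,h^{-1}\subseteq\Lambda
\qquad\text{and}\qquad h\gamma_k(w)h^{-1}=\beta^{\pm1}.
\]
\end{theorem}

The proof has three steps:
\begin{enumerate}
\item[\textbf{(1.)}] Deform $\Lambda$ along with $\Gamma$ until the $a_i$ become parabolic (Section \ref{solitary.1}).
\item[\textbf{(2.)}] Show that $\beta$ consists of $m$ long powers and a bounded remainder (Section \ref{solitary.2}).
\item[\textbf{(3.)}] Recover the isometry $h$ from the trace of $\beta$ (Section \ref{solitary.3}).
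\end{enumerate}

\subsection{Transferring Representations}\label{solitary.1}

Lift $\Lambda$ to $\SL(\R)$. For each $\beta\in\Lambda$ choose $\sigma\beta\in\Gamma$ and a sign $\epsilon_\beta$ with $\tr\beta=\epsilon_\beta\tr\rho_0(\sigma\beta)$. If $\Lambda=\Gamma$, take $\sigma=\mathrm{id}$. For any $\rho\colon\Gamma\to\SL(\C)$, property (S) shows that the numbers $\epsilon_\beta\tr\rho(\sigma\beta)$ satisfy all rational polynomial relations satisfied by the $\tr\beta$. They therefore define a character of $\Lambda$. So there is a representation $\theta_\rho\colon\Lambda\to\SL(\C)$ with
\[
\tr\theta_\rho(\beta)=\epsilon_\beta\tr\rho(\sigma\beta),
\]
and its character depends continuously on that of $\rho$. Applying (S) once more gives, for $\beta\in\Lambda$ and $\gamma\in\Gamma$,
\begin{equation}\label{eq:transfer}
T_\beta=T_\gamma\quad\Longrightarrow\quad\tr\theta_\rho(\beta)=\pm\tr\rho(\gamma)\quad\text{for all }\rho .
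\end{equation}

\begin{lemma}[Transfer of Geometric Finiteness]
The representation $\theta_\rho$ is quasi-Fuchsian for every $\rho\in\mathcal Q$. The representation $\theta_*=\theta_{\rho_*}$ is discrete, faithful and geometrically finite.
\end{lemma}

\begin{proof}
Let $\mathcal Q'$ be the set of $\rho\in\mathcal Q$ for which $\theta_\rho$ is quasi-Fuchsian. It contains $\rho_0$ and is open by (K2). Suppose that $\rho\in\mathcal Q\cup\{\rho_*\}$ lies in its closure. Then $\theta_\rho$ is discrete and faithful by (K2).

Since $T_{\sigma\beta}=T_\beta$, the elements which $\sigma$ sends into a given conjugacy class of $\Gamma$ lie in finitely many conjugacy classes of $\Lambda$. Hence $\theta_\rho$ inherits the finiteness property in (K3) from $\rho$ and is geometrically finite. If $\rho\in\mathcal Q$, then $\theta_\rho$ has no parabolics, so $\rho\in\mathcal Q'$. By connectedness $\mathcal Q'=\mathcal Q$. Now $\rho_*$ lies in the closure of $\mathcal Q'$ by (K1), and the second claim follows.
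\end{proof}

Let $\mathcal B$ be the finite set of cusp generators of $\theta_*$ and their inverses. By (K1), for $b\in\mathcal B$ the element $\sigma b$ is conjugate to $a_i^{\pm n}$ for a unique $i$ and $n\geq1$. We call $i$ the \emph{type} of $b$ and $n$ its \emph{width}. Let $N$ be the least common multiple of the widths. If $\Lambda=\Gamma$, then $N=1$.

\subsection{Counting Cusp Excursions}\label{solitary.2}

Fix $w$ and write $\gamma_k=\gamma_k(w)$. Constants may depend on $w$, but not on $k$ or $\beta$.

\begin{lemma}[Shape of Competitors]\label{lem:shape}
Let $k$ be a large multiple of $N$ and let $\beta\in\Lambda$ satisfy $T_\beta=T_{\gamma_k}$. Then $\beta$ is conjugate to
\begin{equation}\label{eq:shape}
v_1B_{\pi(1)}^{k/N}\cdots v_mB_{\pi(m)}^{k/N},
\end{equation}
where $\pi$ is a permutation, $T_{B_i}=NT_{a_i}$, and the $v_i$ and $B_i$ belong to a finite subset of $\Lambda$ independent of $k$ and $\beta$.
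\end{lemma}

\begin{proof}
For large $k$ the homology class of $\gamma_k$ is not a multiple of any $a_i$, so $\rho_*(\gamma_k)$ is loxodromic. By \eqref{eq:parabolic} and the triangle inequality, its translation length is at most $2m\log k+C$. By \eqref{eq:transfer} the same holds for $\theta_*(\beta)$. Write $\beta$ as in Lemma \ref{lem:cusp}. Then
\begin{equation}\label{eq:budget}
s+\sum_le_l\leq2m\log k+C .
\end{equation}
In particular $n$, $\sum|v_l|$ and $\sum\log(1+j_l)$ are all $O(\log k)$.

Let $J_i$ be the sum of those exponents $j_l$ in \eqref{eq:word} for which $c_l$ has type $i$. Consider the representation $\rho$ which sends $a_i$ to $\mathrm{diag}(2,1/2)$ and the other generators to the identity. By \eqref{eq:transfer} we have $|\tr\theta_\rho(\beta)|\geq2^k/C$. On the other hand, if $c\in\mathcal B$ is not of type $i$, then $\theta_\rho(c)$ has trace $\pm2$, so its powers grow at most linearly. Estimating the norm of the product \eqref{eq:word} gives
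\[
\log|\tr\theta_\rho(\beta)|\leq CJ_i+C\log k .
\]
Thus $J_i\geq k/C$ for every $i$.

For each type we can therefore select an index $l$ with $j_l\geq k/(Cn)$. It satisfies $e_l\geq2\log k-2\log n-C$. Subtracting these $m$ terms from \eqref{eq:budget} leaves
\[
s+\sum_{l\text{ not selected}}e_l\leq2m\log n+C\leq2m\log(1+s)+C' .
\]
It follows that $s$ is bounded. So are $n$, the $|v_l|$ and all exponents which were not selected. After merging the bounded factors, $\beta$ is conjugate to
\[
v_1b_{\pi(1)}^{j_{\pi(1)}}\cdots v_mb_{\pi(m)}^{j_{\pi(m)}},
\]
where the $v_i$ have bounded length, $b_i\in\mathcal B$ has type $i$ and $j_i\geq k/C$. Let $n_i$ be the width of $b_i$.

To determine the exponents, take a Fuchsian $\rho\in\mathcal Q$ and let $\ell_i(\rho)$ be the translation length of $\rho(a_i)$. Conjugates of $b_i$ and $b_{i'}$ have no common nontrivial power for $i\neq i'$, as they represent different cusps. Their images in the discrete group $\theta_\rho(\Lambda)$ thus have no common fixed point. If we diagonalize the $\theta_\rho(b_i)$ and expand the trace of the product, the term containing all the larger eigenvalues therefore has a nonzero coefficient. Hence
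\[
2\log|\tr\theta_\rho(\beta)|=\sum_in_ij_i\,\ell_i(\rho)+O(1).
\]
In the same way $2\log|\tr\rho(\gamma_k)|=k\sum_i\ell_i(\rho)+O(1)$, and the two left-hand sides agree by \eqref{eq:transfer}.

The functions $\ell_i$ are linearly independent on Teichmüller space. Indeed, twisting along the other generator in the handle of $a_i$ changes $\ell_i$ and none of the others. Using $m$ suitable representations $\rho$ we obtain $n_ij_i=k+O(1)$ for each $i$. We absorb the bounded differences $j_i-k/n_i$ into the $v_i$ and put $B_i=b_i^{N/n_i}$.
\end{proof}

\subsection{Completing the Proof}\label{solitary.3}

\begin{proof}[Proof of Theorem \ref{thm:words}]
Suppose the conclusion fails for some $w$ and infinitely many $k=N\kappa$, with counterexamples $\beta_k$. We may conjugate the $\beta_k$ and pass to a subsequence so that they are given by \eqref{eq:shape} with fixed $v_i$, $B_i$ and $\pi$.

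Put $A_i=a_i^N$, $u_1=w$ and $u_2=\dots=u_m=1$, and read indices modulo $m$. Represent $A_i$ and $B_i$ by matrices of positive trace and diagonalize them over $\R$:
\[
A_i=P_iD_iP_i^{-1},\qquad B_i=Q_iD_iQ_i^{-1},\qquad D_i=\mathrm{diag}(t_i,t_i^{-1}),\quad t_i=\e^{NT_{a_i}/2}.
\]
Let $G_i=P_{i-1}^{-1}u_iP_i$, with rows and columns labelled by $\pm1$. Then
\begin{equation}\label{eq:expsum}
\pm\tr\gamma_k=\sum_{\varepsilon\in\{\pm1\}^m}c(\varepsilon)\Big(\prod_it_i^{\varepsilon_i}\Big)^\kappa,
\qquad c(\varepsilon)=\prod_iG_i(\varepsilon_{i-1},\varepsilon_i).
\end{equation}
The trace of $\beta_k$ has an analogous expansion, with coefficients $c'(\varepsilon)$ formed along the cyclic order given by $\pi$. No entry of the transition matrices vanishes, because consecutive axes have no common endpoint, as in the proof of Lemma \ref{lem:shape}.

By \eqref{eq:distinct} the bases of the exponentials in \eqref{eq:expsum} are distinct positive numbers. The two traces agree up to sign for infinitely many $\kappa$. Comparing growth rates gives
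\begin{equation}\label{eq:coeff}
c'=\pm c
\end{equation}
with a sign independent of $\varepsilon$.

Given $i\neq j$, fix all coordinates of $\varepsilon$ except $\varepsilon_i,\varepsilon_j$ and form the ratio
\[
\frac{c(+,+)\,c(-,-)}{c(+,-)\,c(-,+)}.
\]
If $i$ and $j$ are not cyclic neighbours, it equals $1$. If they are, then exactly one factor of $c$ involves both, since $m\geq4$. The ratio then differs from $1$, because that factor is an invertible matrix. The same reasoning applies to $c'$. By \eqref{eq:coeff}, the cyclic order given by $\pi$ is therefore the standard one or its reverse.

In the second case we replace $\beta_k$ and the $B_i$ by their inverses and choose the $Q_i$ accordingly. After a cyclic conjugation we then have
\[
\beta_k=v_1B_1^\kappa\cdots v_mB_m^\kappa,\qquad
c'(\varepsilon)=\prod_iG_i'(\varepsilon_{i-1},\varepsilon_i),\qquad G_i'=Q_{i-1}^{-1}v_iQ_i ,
\]
and \eqref{eq:coeff} holds for the same reason as before.

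Equality of the ratios for the pair $(i-1,i)$ says that the entrywise quotient of $G_i'$ by $G_i$ has rank one. Write it as $x_i(\varepsilon_{i-1})y_i(\varepsilon_i)$. By \eqref{eq:coeff}, the product $y_i(\varepsilon_i)x_{i+1}(\varepsilon_i)$ does not depend on $\varepsilon_i$. With $Y_i=\mathrm{diag}(y_i(+),y_i(-))$ this means that $G_i'=Y_{i-1}^{-1}G_iY_i$ in $\PGL$. The isometries $h_i=Q_iY_i^{-1}P_i^{-1}$ therefore satisfy
\[
B_i=h_iA_ih_i^{-1},\qquad v_i=h_{i-1}u_ih_i^{-1}.
\]
Put $h=h_m$. Multiplying these identities gives $\beta_k=h\gamma_kh^{-1}$. For $i\geq2$ we have $h_{i-1}=v_ih_i$, so every $h_i$ lies in $\Lambda h$. Consequently $hA_ih^{-1}\in\Lambda$ for all $i$, and $hwh^{-1}=v_1h_1h^{-1}\in\Lambda$. Thus $\beta_k$ was not a counterexample.
\end{proof}

We draw two consequences. Call $\gamma\in\Gamma\setminus\{1\}$ \emph{solitary} if every element of $\Gamma$ with translation length $T_\gamma$ is conjugate in $\wG$ to $\gamma$ or $\gamma^{-1}$.

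\begin{corollary}[Solitary Geodesics]\label{cor:solitary}
For every $w\in\Gamma$, the element $\gamma_k(w)$ is solitary for all sufficiently large $k$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:words} with $\Lambda=\Gamma$. Then $h\Gamma h^{-1}\subseteq\Gamma$, with equality because the covolumes agree. So $h\in\wG$ by Lemma \ref{lem:comm}.
\end{proof}

\begin{corollary}[Commensurability]\label{cor:comm}
Let $\Gamma_1\subseteq\Gamma$ have finite index. Every surface group $\Lambda$ with the same set of translation lengths as $\Gamma_1$ is conjugate in $\PGL$ to a subgroup of $\Gamma$.
\end{corollary}

\begin{proof}
Let $\mathcal H$ be the set of $h\in\PGL$ which conjugate both $a_1^N$ and $a_2^N$ into $\Lambda$. It is a finite union of cosets $\Lambda h$. Indeed, by cocompactness each coset meets a fixed compact set. On that set the pair $(ha_1^Nh^{-1},ha_2^Nh^{-1})\in\Lambda^2$ takes finitely many values, and it determines $h$.

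If $w\in\Gamma_1$ and $k$ is sufficiently divisible, then $\gamma_k(w)\in\Gamma_1$, so its length occurs in $\Lambda$. Theorem \ref{thm:words} gives $h\in\mathcal H$ with $w\in h^{-1}\Lambda h$. Thus $\Gamma_1$ is the union of finitely many subgroups $\Gamma_1\cap h^{-1}\Lambda h$. By Neumann's lemma \cite{Neu54} one of them has finite index in $\Gamma_1$. Being a lattice, it also has finite index in $h^{-1}\Lambda h$. The first part of Lemma \ref{lem:comm} gives $h^{-1}\Lambda h\subseteq\wG$, and the second gives $h^{-1}\Lambda h\subseteq\Gamma$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

In Section \ref{proof.1} we show that solitary geodesics detect every homogeneous polynomial relation between orbit integrals. In Section \ref{proof.2} we apply this to the weights of Lemma \ref{lem:moments}.

\subsection{Separating Weights}\label{proof.1}

Let $\Gamma_0\subseteq\Gamma$ be normal of finite index and let $\gamma_0\in\Gamma$. Let $E$ be a finite-dimensional space of smooth functions on $S\Hy^2$, each invariant under $\Gamma'=\langle\gamma_0,\Gamma_0\rangle$. For $\gamma\in\Gamma'\setminus\{1\}$, let $\xi_\gamma\in E^*$ be integration over one period of the oriented axis of $\gamma$.

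\begin{lemma}[Solitary Geodesics Suffice]\label{lem:dense}
The coset $\gamma_0\Gamma_0$ contains solitary elements. If a homogeneous polynomial $\Phi$ on $E^*$ vanishes at $\xi_\gamma$ for all of them, then it vanishes on the span of $\{\xi_u\mid u\in\Gamma_0\setminus\{1\}\}$.
\end{lemma}

\begin{proof}
Below, $k$ runs through the multiples of $[\Gamma:\Gamma_0]$. Then $a_i^k\in\Gamma_0$ and $\gamma_k(w)\in w\Gamma_0$. So Corollary \ref{cor:solitary} gives the first claim, and with it the second for constant $\Phi$. We may assume from now on that $\Phi$ has positive degree and the span is nonzero.

We use the following standard shadowing estimate. Suppose that $c_l,w_l\in\Gamma'$, indexed by $l\in\mathbb Z/p$, are such that $c_{l-1}$ never commutes with $w_lc_lw_l^{-1}$. Then there are $\eta\in E^*$ and $\delta>0$ with
\begin{equation}\label{eq:shadow}
\xi_{w_1c_1^{k_1}\cdots w_pc_p^{k_p}}=\sum_lk_l\,\xi_{c_l}+\eta+O\big(\e^{-\delta\min k_l}\big)
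\qquad\text{as }\min k_l\to\infty.
\end{equation}
To see this, let $\alpha_l$ be the geodesic from the repelling fixed point of $c_{l-1}$ to the attracting fixed point of $w_lc_lw_l^{-1}$. The axis of the cyclic conjugate beginning with $w_l$ converges to $\alpha_l$ exponentially fast. So the closed geodesic is exponentially close to $\alpha_l$ along a segment whose length is a small multiple of $\min k_l$. Between two such segments it is exponentially close to the closed geodesic of $c_l$, by convexity. The functions in $E$ are Lipschitz, and \eqref{eq:shadow} follows.

Choose $u_1,\dots,u_d\in\Gamma_0$ such that the $\xi_{u_i}$ form a basis of the span. No two of them commute. Conjugating them in $\Gamma_0$ does not change the $\xi_{u_i}$. We may therefore also assume that $u_d$ does not commute with $a_1$ and that $\gamma_0u_1\gamma_0^{-1}$ does not commute with $a_m$. Fix positive integers $t_1,\dots,t_d$ and put
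\[
w_n=\gamma_0u_1^{nt_1}\cdots u_d^{nt_d}.
\]
For fixed $n$, estimate \eqref{eq:shadow} gives
\[
\xi_{\gamma_k(w_n)}=k\zeta+\eta_n+O_n(\e^{-\delta_nk}),
\]
with $\zeta$ independent of $n$. By Corollary \ref{cor:solitary}, $\Phi$ vanishes at the left-hand side for large $k$. The polynomial $k\mapsto\Phi(k\zeta+\eta_n)$ thus tends to zero along an arithmetic progression. It vanishes identically, and so $\Phi(\eta_n)=0$.

Now apply \eqref{eq:shadow} with the powers of the $u_i$ included among the long factors. This shows that $\eta_n=n\sum_it_i\xi_{u_i}+O(1)$. By homogeneity $\Phi(\sum_it_i\xi_{u_i})=0$. Since the positive integers $t_i$ were arbitrary, $\Phi$ vanishes on the whole span.
\end{proof}

\subsection{Recovering the Potential}\label{proof.2}

We use the injectivity theorem of \cite{GK80}, which needs no assumption on multiplicities: a smooth function on a closed negatively curved surface vanishes if all its integrals over closed geodesics vanish.

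\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that the two operators are isospectral.

\smallskip
\textbf{(1.) A common cover.} Apply Lemma \ref{lem:trace} on $M_j$ to $\sqrt{\Delta+C_0+V_j}$, with $q=\mathrm{id}$ and $B=1$. The singular support of the wave trace in $t>0$ is exactly the set of lengths of closed geodesics. So $\Gamma_1$ and $\Gamma_2$ have the same set of translation lengths. By Corollary \ref{cor:comm} we may conjugate $(\Gamma_2,V_2)$ so that $\Gamma_2\subseteq\Gamma$.

Choose $\Gamma_0\subseteq\Gamma_1\cap\Gamma_2$ normal of finite index in $\wG$. The finite group $F=\wG/\Gamma_0$ acts on $M_0=\Gamma_0\backslash\Hy^2$, and $L^2(M_j)$ is the space of invariants of $F_j=\Gamma_j/\Gamma_0$. Let $E\subseteq C^\infty(M_0)$ be spanned by the functions $V_j\circ x$ with $j=1,2$ and $x\in F$.

\smallskip
\textbf{(2.) Symmetrizing the wave trace.} For $q\in F$ put $\Theta(q,V)=\tr(q^*U_V(t))$, the trace being taken on $M_0$. We have
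\begin{equation}\label{eq:symm}
\Theta(y^{-1}qy,V\circ y)=\Theta(q,V)=\Theta(q^{-1},V),\qquad y\in F .
\end{equation}
The first identity holds because $y$ is an isometry, and the second because the kernel of $U_V(t)$ is symmetric. Define measures on $E$ by
\[
\mu_j^q=\sum_{\substack{x\in F_j\backslash F\\ xqx^{-1}\in F_j}}\delta_{V_j\circ x},
\qquad \nu^q=\mu_1^q-\mu_2^q .
\]
They are supported on $q$-invariant functions and vanish unless $q\in\Gamma/\Gamma_0$. Moreover $\nu^{q^{-1}}=\nu^q$, and the map $V\mapsto V\circ y$ sends $\nu^q$ to $\nu^{y^{-1}qy}$. By \eqref{eq:symm}, the wave trace on $M_j$ equals
\begin{equation}\label{eq:cover}
\frac1{|F_j|}\sum_{q\in F_j}\Theta(q,V_j)=\frac1{|F|}\sum_{q\in F}\int\Theta(q,V)\dd\mu_j^q(V).
\end{equation}
Writing $W(q)=\int\Theta(q,V)\dd\nu^q(V)$, isospectrality therefore gives
\begin{equation}\label{eq:W}
\sum_{q\in\Gamma/\Gamma_0}W(q)=0,\qquad W(y^{-1}q^{\pm1}y)=W(q).
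\end{equation}

\smallskip
\textbf{(3.) All moments vanish.} Fix $q\in\Gamma/\Gamma_0$ and let $E^q\subseteq E$ be the subspace of $q$-invariant functions. Suppose that $\nu^q$ annihilates all polynomials of degree less than $n$, which is an empty condition for $n=0$. Define
\[
\Phi(\xi)=\int\xi(V)^n\dd\nu^q(V),\qquad\xi\in(E^q)^* .
\]
Let $\gamma$ be a solitary element of the coset $q$, and put $L=T_\gamma$. If $q'$ is not conjugate in $F$ to $q^{\pm1}$, then $\Fix(q',L)$ is empty, so $W(q')$ is smooth near $L$. All other terms of the sum in \eqref{eq:W} are equal to $W(q)$. Hence $W(q)$ is smooth near $L$.

By Lemma \ref{lem:moments}, $W(q)=\tr(q^*\e^{-\ii tP}B(t))$ with $B(t)$ of order $-n$. Every orbit in $\Fix(q,L)$ comes from the axis of some $y^{-1}\gamma^{\pm1}y$ lying in the coset $q$. Such a $y$ conjugates $q$ to $q^{\pm1}$ and therefore preserves $\nu^q$. Integrals of potentials do not depend on orientation. It follows that $b_L$ has the constant value $(-\ii/2)^n\Phi(\xi_\gamma)/n!$ on the nonempty set $\Fix(q,L)$. Lemma \ref{lem:trace} now forces $\Phi(\xi_\gamma)=0$.

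By the injectivity theorem on $M_0$, the functionals $\xi_u$ with $u\in\Gamma_0\setminus\{1\}$ span $(E^q)^*$. Lemma \ref{lem:dense} gives $\Phi\equiv0$. The $n$-th powers of linear forms span the homogeneous polynomials of degree $n$, so $\nu^q$ annihilates these too. By induction it annihilates all polynomials. As it is finitely supported, we conclude that
\[
\mu_1^q=\mu_2^q\qquad\text{for all }q\in F.
\]

\smallskip
\textbf{(4.) Conclusion.} Taking $q=1$ shows that $V_2=V_1\circ y$ for some $y\in\wG$. Replacing $(\Gamma_2,V_2)$ by $(y\Gamma_2y^{-1},V_2\circ y^{-1})$ does not change the measures $\mu_2^q$, so we may assume $V_2=V_1$. Then $\Gamma_1,\Gamma_2\subseteq H$. For $q\in H/\Gamma_0$, the mass of $\mu_j^q$ at $V_1$ is the number of fixed points of $q$ on $\Gamma_j\backslash H$. The two permutation representations thus have the same character, which proves (1) and (2).

The converse is Sunada's theorem. It follows from \eqref{eq:cover} with $H/\Gamma_0$ in place of $F$.
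\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $\Gamma_2=\Gamma_1$, the isometry $h$ in Theorem \ref{thm:main} commensurates $\Gamma$, so it lies in $\wG$. There are at most $[\wG:\Gamma_1]$ functions $V_1\circ h$ with $h\in\wG$. This gives (1) and (2). Part (3) is the case $V_1=V_2=0$ together with Corollary \ref{cor:comm}.
\end{proof}

\section{Completeness of Patterson-Sullivan Distributions}\label{ps}

We now return to the weighted zeta function. Let $\phi_j$ be a real orthonormal eigenbasis on $M$ with $\Delta\phi_j=(1/4+r_j^2)\phi_j$, and let $\PS_j$ be the associated normalized Patterson-Sullivan distributions. The residue formula \cite[Thm.~5.1]{SW21}, which builds on \cite{GHW21}, states that for $r>0$ and every smooth weight
\begin{equation}\label{eq:residue}
\mathrm{Res}_{\lambda=-1/2+\ii r}\,Z_f(\lambda)=\sum_{r_j=r}\PS_j(f).
\end{equation}
We also use the intertwining formula of Anantharaman and Zelditch and its stationary phase expansion \cite[Thm.~1.1 and Sec.~4]{AZ07}. The first two terms give a differential operator $D$ on $SM$ such that
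\begin{equation}\label{eq:AZ}
\PS_j(f)=\langle\Op(f)\phi_j,\phi_j\rangle+r_j^{-1}\langle\Op(Df)\phi_j,\phi_j\rangle+O(r_j^{-2}),
\end{equation}
where $\Op(f)$ is a pseudodifferential operator of order zero with principal symbol $f$.

\begin{proof}[Proof of Theorem \ref{thm:res}]
We may assume $f=f^+$. If $f=Xu$, every term of $Z_f$ vanishes. Otherwise the smooth Liv\v{s}ic theorem \cite{LMM86} provides a closed geodesic over which $f$ has nonzero integral. By Lemma \ref{lem:dense} with $\Gamma_0=\Gamma$ and $E=\C f$, there is a solitary one. Let $L$ be its length. Since $f=f^+$, all geodesics of length $L$ give the same integral, and
\[
I=\sum_{T_\gamma=L}\int_{\gamma^\#}f\neq0 .
\]

Let $P$ be a positive function of $\Delta$ with $P\phi_j=r_j\phi_j$ for all but finitely many $j$. Apply Lemma \ref{lem:trace} with $q=\mathrm{id}$ and $B=\Op(f)+\Op(Df)P^{-1}$. An interval $[S,S+1]$ contains $O(S)$ of the $r_j$, so the remainder in \eqref{eq:AZ} contributes $O(1/S)$. With \eqref{eq:residue} we obtain
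\[
\sum_{r>0}\widehat\chi(r-S)\,\mathrm{Res}_{\lambda=-1/2+\ii r}\,Z_f(\lambda)
=\frac{\e^{\ii SL}\,I}{2\sinh(L/2)}+O(1/S).
\]
Take absolute values and integrate over $R/4\leq S\leq R/2$. The residues grow at most polynomially and $\widehat\chi$ is a Schwartz function, so the terms with $r>R$ are negligible. This proves the lower bound.

Finally, the distributions $\mathcal T_{-1/2+\ii r}$ are symmetric and flow-invariant. If they all annihilate $f$, then $f^+=Xu$, so every symmetric flow-invariant distribution annihilates $f$. Density follows from the Hahn-Banach theorem.
\end{proof}

Let us place these results among the earlier ones. The uniqueness theorem of \cite{GK80}, and its extension to higher dimensions by Croke and Sharafutdinov \cite{CS98}, read off $\int_\gamma V$ from the wave trace one geodesic at a time and need a simple length spectrum to do so. The coincidences of lengths which persist on all of Teichmüller space were found by Horowitz \cite{Hor72} and Randol \cite{Ran80} and studied by Leininger \cite{Lei03}, who related them to complex characters. We do not classify these coincidences. Corollary \ref{cor:solitary} and Lemma \ref{lem:dense} show that enough geodesics avoid them. Brooks' examples \cite{Bro87} show that uniqueness can fail on covers, and Theorem \ref{thm:main} describes exactly when it does.

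For $V=0$, Wolpert \cite{Wol79} proved that a hyperbolic surface outside a proper analytic subset of Teichmüller space is determined by its spectrum. See Battista, Le Quellec and Souto \cite{BLS26} for recent variants. Corollary \ref{cor:main}(3) also covers points of the exceptional set, namely Sunada's examples over a very general base. For these it answers the question of whether isospectral hyperbolic surfaces are commensurable, which Reid \cite{Rei92,Rei14} settled in the arithmetic case. Pesce's generic converse to Sunada's theorem \cite{Pes97} concerns variable metrics and assumes a common cover from the outset. The recent local rigidity theorems of DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO26} and of Humbert \cite{Hum26} concern the determination of the metric rather than of a potential.

Several of our tools have precedents. The use of high powers to extract the positions of fixed points from lengths is familiar from marked length spectrum rigidity \cite{Ota90} and from \cite{Wol79}. The moments in Lemma \ref{lem:moments} are analogous to Weinstein's band invariants \cite{Wei77}. Deducing lower bounds for diagonal matrix elements from a nonzero term of the weighted trace formula is due to Zelditch \cite{Zel94}. The new point in Theorem \ref{thm:res} is that such a term exists whenever $f^+$ is not a coboundary.

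\begin{remark}
Property (S) is essential for our argument. We obtain nothing for surfaces with algebraic traces, and in particular nothing for arithmetic surfaces.
\end{remark}

\appendix

\section{Explicit Very General Surfaces}\label{examples}

Let $\ell_1,\dots,\ell_{3g-3}$ and $\tau_1,\dots,\tau_{3g-3}$ be Fenchel-Nielsen coordinates of $M$, with twists measured in units of length. The numbers $\e^{\ell_i}$ are algebraic over the trace field. So are the $\e^{\tau_i}$: the trace of a curve dual to the $i$-th pants curve is a nonconstant Laurent polynomial in $\e^{\tau_i/2}$, with coefficients algebraic over the field generated by the $\e^{\ell_j}$.

Suppose that the $6g-6$ coordinates are algebraic numbers which are linearly independent over $\Q$. By the Lindemann-Weierstrass theorem their exponentials are algebraically independent, so $M$ is very general. For example, on a surface of genus three with Fenchel-Nielsen coordinates
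\[
\sqrt2,\ \sqrt3,\ \sqrt5,\ \sqrt7,\ \sqrt{11},\ \sqrt{13},\ \sqrt{17},\ \sqrt{19},\ \sqrt{23},\ \sqrt{29},\ \sqrt{31},\ \sqrt{37},
\]
no two distinct potentials have the same spectrum.

\begin{thebibliography}{DDMO26}

\bibitem[AZ07]{AZ07} N.~Anantharaman and S.~Zelditch, \emph{Patterson-Sullivan distributions and quantum ergodicity}, Ann. Henri Poincaré \textbf{8} (2007).

\bibitem[BLS26]{BLS26} L.~Battista, N.~Le Quellec and J.~Souto, \emph{A theorem of Wolpert, and some variations}, arXiv:2607.12977.

\bibitem[Bon86]{Bon86} F.~Bonahon, \emph{Bouts des variétés hyperboliques de dimension 3}, Ann. of Math. \textbf{124} (1986).

\bibitem[Bro87]{Bro87} R.~Brooks, \emph{On manifolds of negative curvature with isospectral potentials}, Topology \textbf{26} (1987).

\bibitem[Chu68]{Chu68} V.~Chuckrow, \emph{On Schottky groups with applications to Kleinian groups}, Ann. of Math. \textbf{88} (1968).

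\bibitem[CS83]{CS83} M.~Culler and P.~Shalen, \emph{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. \textbf{117} (1983).

\bibitem[CS98]{CS98} C.~Croke and V.~Sharafutdinov, \emph{Spectral rigidity of a compact negatively curved manifold}, Topology \textbf{37} (1998).

\bibitem[DDMO26]{DDMO26} J.~DeWitt, S.~Durham, J.~Marshall Reber and T.~A.~O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem[DG75]{DG75} J.~Duistermaat and V.~Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975).

\bibitem[Don78]{Don78} H.~Donnelly, \emph{On the wave equation asymptotics of a compact negatively curved manifold}, Invent. Math. \textbf{45} (1978).

\bibitem[GHW21]{GHW21} C.~Guillarmou, J.~Hilgert and T.~Weich, \emph{High frequency limits for invariant Ruelle densities}, Ann. H. Lebesgue \textbf{4} (2021).

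\bibitem[GK80]{GK80} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology \textbf{19} (1980).

\bibitem[Gre63]{Gre63} L.~Greenberg, \emph{Maximal Fuchsian groups}, Bull. Amer. Math. Soc. \textbf{69} (1963).

\bibitem[Hor72]{Hor72} R.~Horowitz, \emph{Characters of free groups represented in the two-dimensional special linear group}, Comm. Pure Appl. Math. \textbf{25} (1972).

\bibitem[HS89]{HS89} A.~Haas and P.~Susskind, \emph{The geometry of the hyperelliptic involution in genus two}, Proc. Amer. Math. Soc. \textbf{105} (1989).

\bibitem[Hum26]{Hum26} T.~Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.

\bibitem[Jor76]{Jor76} T.~J{\o}rgensen, \emph{On discrete groups of Möbius transformations}, Amer. J. Math. \textbf{98} (1976).

\bibitem[Lei03]{Lei03} C.~Leininger, \emph{Equivalent curves in surfaces}, Geom. Dedicata \textbf{102} (2003).

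\bibitem[LMM86]{LMM86} R.~de la Llave, J.~Marco and R.~Moriyón, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v{s}ic cohomology equation}, Ann. of Math. \textbf{123} (1986).

\bibitem[Mar91]{Mar91} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mas83]{Mas83} B.~Maskit, \emph{Parabolic elements in Kleinian groups}, Ann. of Math. \textbf{117} (1983).

\bibitem[Neu54]{Neu54} B.~H.~Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954).

\bibitem[Ohs98]{Ohs98} K.~Ohshika, \emph{Geometrically finite Kleinian groups and parabolic elements}, Proc. Edinburgh Math. Soc. \textbf{41} (1998).

\bibitem[Ota90]{Ota90} J.-P.~Otal, \emph{Le spectre marqué des longueurs des surfaces à courbure négative}, Ann. of Math. \textbf{131} (1990).

\bibitem[Pes97]{Pes97} H.~Pesce, \emph{Une réciproque générique du théorème de Sunada}, Compositio Math. \textbf{109} (1997).

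\bibitem[Ran80]{Ran80} B.~Randol, \emph{The length spectrum of a Riemann surface is always of unbounded multiplicity}, Proc. Amer. Math. Soc. \textbf{78} (1980).

\bibitem[RBC96]{RBC96} A.~Rapinchuk, V.~Benyash-Krivetz and V.~Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. \textbf{93} (1996).

\bibitem[Rei92]{Rei92} A.~Reid, \emph{Isospectrality and commensurability of arithmetic hyperbolic 2- and 3-manifolds}, Duke Math. J. \textbf{65} (1992).

\bibitem[Rei14]{Rei14} A.~Reid, \emph{Traces, lengths, axes and commensurability}, Ann. Fac. Sci. Toulouse Math. \textbf{23} (2014).

\bibitem[Sin72]{Sin72} D.~Singerman, \emph{Finitely maximal Fuchsian groups}, J. London Math. Soc. \textbf{6} (1972).

\bibitem[Sun85]{Sun85} T.~Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. \textbf{121} (1985).

\bibitem[SW21]{SW21} P.~Schütte and T.~Weich, \emph{Meromorphic continuation of weighted zeta functions on open hyperbolic systems}, with an appendix by S.~Barkhofen, P.~Schütte and T.~Weich, arXiv:2112.05791.

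\bibitem[Wei77]{Wei77} A.~Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. \textbf{44} (1977).

\bibitem[Wol79]{Wol79} S.~Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. \textbf{109} (1979).

\bibitem[Zel94]{Zel94} S.~Zelditch, \emph{On the rate of quantum ergodicity II: lower bounds}, Comm. Partial Differential Equations \textbf{19} (1994).

\end{thebibliography}

\end{document}
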